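\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\SH}{\mathcal S}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generalized hydrodynamics for the cubic NLS]{Generalized hydrodynamics for the cubic nonlinear Schr\"odinger equation in an external field.}
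\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on the circle, in a smooth external field, in the Euler (semiclassical) scaling. From the Weyl function of the auxiliary Dirac operator we build a local Lyapunov exponent and its current. For arbitrary data of bounded energy we show that every limit point of this pair solves, for all times, the kinetic equation of generalized hydrodynamics with the force term. Neither randomness nor local equilibrium is assumed. In the absence of the field we prove that the limit exists and is determined by the initial Lyapunov exponent. This covers WKB data with any square integrable amplitude, beyond the breaking time, and junctions of Gibbs states.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Statement of the problem.}
Since the work of Whitham it has been expected that the slow, large scale motion of a nonlinear wave field is governed by its averaged conservation laws. We study this question for the Gross--Pitaevskii equation
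\begin{equation}\label{gp}
i\e\psi_t=-\e^2\psi_{xx}+2|\psi|^2\psi+U(x)\psi,\qquad x\in\T=\R/\mathbb Z,
\end{equation}
where $U$ is smooth and real. The limit $\e\to0$ is the semiclassical limit. In the variables $x/\e,\,t/\e$ it is also the Euler limit for a field of finite density on a circle of length $1/\e$. For $U=0$ the equation is the integrable cubic NLS. A general field destroys the higher integrals.

For smooth WKB data $Ae^{iS/\e}$ the limit obeys the equations of gas dynamics until their solution breaks. This was proved by Grenier \cite{Gr} and, with a field, by Carles \cite{Ca}. After breaking, rigorous results concern $U=0$ and special data on the line. Jin, Levermore and McLaughlin \cite{JLM} adapted the method of Lax and Levermore \cite{LL} to single well data, which they replace by nearby reflectionless data. Jenkins \cite{Je} treated a sharp step.

A prediction for general states, including thermal ones, comes from generalized hydrodynamics \cite{CDY,BCDF}, a relative of the theory of soliton gases \cite{El}. The force term is due to Doyon and Yoshimura \cite{DY}; for the NLS see \cite{DBDM,Sp,LPB}. The local state is a density $n(x,t,k)\ge0$, the weak limit of $|\psi|^2$ is $\int n\,dk$, and
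\begin{gather}
\p_tn+\p_x(vn)-U'(x)\,\p_kn=0,\label{kin}\\
v(k)=2k+2\,\mathrm{p.v.}\!\int\frac{v(k')-v(k)}{(k-k')^2}\,n(k')\,dk'.\label{vel}
\end{gather}
Equations of this type have been derived from the microscopic dynamics for hard rods \cite{BDS}, for the box--ball system \cite{CS} and recently, by Aggarwal and Nicoletti \cite{AN}, for the Toda lattice. H\"ubner and Doyon \cite{HD} solved the Cauchy problem for the force free kinetic equation with an integrable kernel, which the kernel in \eqref{vel} is not. As far as we know, \eqref{kin}--\eqref{vel} have not been derived from \eqref{gp}, even for $U=0$. The goal of this paper is to give such a derivation.

We use the Weyl function as in Vaninsky \cite{Va}. To describe the Poisson structure of the periodic NLS he takes it as the basic variable. He works where it is holomorphic and does not use branch points or divisors. The transition matrix acts on the Weyl function by linear fractional maps, the half-planes carrying it are glued along the real axis, and the field is recovered at infinity. Similar features appear in our treatment of modulation theory, which is usually written in terms of branch points \cite{FFM,FL}. We do not use his explicit formula for the bracket. The spectral curve has no useful limit as $\e\to0$. The half-planes do, and their gluing survives as a subharmonicity property.

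\subsection{The kinetic equation in the complex plane.}
We write $\la=\xi+i\eta$. Functions on the upper half-plane $\C_+$ are always extended by $h(\bar\la)=h(\la)$. The symbols $\nabla$, $\operatorname{div}$ and $\Delta$ refer to $\la$. A function in $L^1_\loc(\C)$ is called subharmonic if its distributional Laplacian is nonnegative.

Suppose for a moment that $n$ and $vn$ are Schwartz functions of $k$, and put
$$
\ga=\frac{|\eta|}2+\int\frac{|\eta|\,n(k)}{|\la-k|^2}\,dk,\qquad
\om=-\xi|\eta|-\int\frac{|\eta|\,v(k)n(k)}{|\la-k|^2}\,dk .
$$
On the real axis these functions equal $\pi n$ and $-\pi vn$. Their Laplacians are measures on the real axis, with densities $1-2\pi|\p_k|n$ and $-2k+2\pi|\p_k|(vn)$. Hence equation \eqref{kin}, and equation \eqref{vel} multiplied by $n$, are equivalent to
\begin{gather}
\p_t\ga=\p_x\om+U'(x)\,\p_\xi\ga,\label{ghd}\\
\operatorname{div}(\ga\nabla\om-\om\nabla\ga)=0\quad\text{in }\C.\label{clo}
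\end{gather}
This form needs very little regularity, and we adopt it.

Let $\HH$ be the space of real functions which are harmonic in $\C_+$ and bounded on bounded subsets of $\C_+$. A pair $\ga,\om\in\HH\cap H^1_\loc(\C)$ is \emph{compatible} if $\ga$ is subharmonic, $\ga\ge|\eta|/2$, and \eqref{clo} holds. A function $h\in\HH$ is \emph{negligible} if $|h|\le C(1+|\la|)^2$, $h$ is bounded on $\{|\eta|\ge|\xi|/2\}$, and $h(i\kappa)\to0$ as $\kappa\to\infty$. We show in Theorem \ref{closure} that for a given $\ga$ there is at most one compatible $\om$ such that $\om+\xi|\eta|$ is negligible. We denote it by $\om[\ga]$. With $\om=\om[\ga]$, equation \eqref{ghd} is a closed equation for $\ga$.

\begin{exa}{\bf Plane waves.}
Let $s=\sqrt{\varrho-(\la-u)^2/4}$ with $\Re s>0$, and let $\ga=\Re s$. Then $\om[\ga]=-\Re\,((\la+u)s)$. This follows from Theorem \ref{closure}, since both functions vanish on two real half-lines and are harmonic elsewhere. Here $n$ is a semicircle and $v=k+u$. Equation \eqref{ghd} becomes the system of gas dynamics
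$$
\varrho_t+2(\varrho u)_x=0,\qquad u_t+2uu_x+2\varrho_x+U'=0 .
$$
\end{exa}

\begin{exa}{\bf Finite gap waves.}
Let $\ga$ be the imaginary part of the quasimomentum of a finite gap potential. For the same reason $\om[\ga]$ is the imaginary part of the quasienergy. For $U=0$ equation \eqref{ghd} is then the Whitham system in the form of \cite{FFM,FL}.
\end{exa}

\subsection{The hydrodynamic limit.}
Let $\X(x,t,\la)$, $\la\in\C_+$, be the Weyl function of $\psi(\cdot,t)$, defined in Section 2.1. It takes values in the unit disc. We put
\begin{equation}\label{dens}
\ga^\e=\frac\eta2\,\frac{1+|\X|^2}{1-|\X|^2},\qquad
\om^\e=-2\xi\ga^\e+2\eta\,\frac{\Im(\bar\psi\X)}{1-|\X|^2}.
\end{equation}
The mean of $\ga^\e$ is the Lyapunov exponent; this is the Dirac version of a formula of Kotani \cite{Ko}. We prove two results.

\begin{itemize}
\item For any $U$ and any data of bounded energy, every weak limit point of $(\ga^\e,\om^\e)$ solves \eqref{ghd} with $\om=\om[\ga]$, globally in time (Theorem \ref{main}).
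\item For $U=0$ the energy may be infinite. If $\ga^\e$ converges at $t=0$, then $\ga^\e$ and $|\psi|^2$ converge at all times. The limit is characterized in terms of the initial value of $\ga$ (Theorem \ref{conv}).
\end{itemize}
For $U\ne0$ we do not prove uniqueness for \eqref{ghd}, so in that case we obtain convergence only along subsequences.

The mechanism is easiest to see for $U=0$. The limit form $\ga\,dx+\om\,dt$ is then the differential of a function $F$. The transition matrix $T$ between two points $p,q$ of space-time is entire in $\la$, so $\e\log\|T\|$ is subharmonic. Off the real axis $T$ is diagonalized by the Weyl functions, and $\e\log\|T\|\to|F(p,\la)-F(q,\la)|$. So this modulus is subharmonic \emph{across} the real axis. For $q\to p$ this gives \eqref{clo}. For $q$ on the initial line it determines $F(p,\cdot)$.

With a field the argument works only in very small boxes. But \eqref{clo} is linear in the determinants $\ga(\la)\om(\mu)-\om(\la)\ga(\mu)$, and these are weakly continuous. This carries \eqref{clo} from the small boxes to the macroscopic scale.

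Several other ideas are borrowed. Subharmonicity of Lyapunov exponents was exploited by Craig and Simon \cite{CrS}. The function $F$ is analogous to the height fields of \cite{HD}. Our uniqueness proof is modelled on Kruzhkov's doubling of variables \cite{Kr}. Compensated compactness \cite{Mu} was used in hydrodynamic limits by Fritz and T\'oth \cite{FT}. Lemma \ref{tame} is a finite density version of equicontinuity arguments such as those in \cite{HKV}.

\subsection{Content of the paper.}
Section 2 contains the identities and estimates for the Weyl function. Section 3 contains the potential theory. In Section 4 we prove the two theorems and give examples of initial data.

\section{The Spectral Problem.}

\subsection{The Weyl function.}
In this section $\psi$ is a smooth solution of \eqref{gp}. The common period of $\psi$ and $U$ is arbitrary, except in Section 2.3. We put $\delta=\|U'\|_\infty$ and $\sigma_3=\operatorname{diag}(1,-1)$, and
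\begin{gather*}
Y=\begin{pmatrix}0&\bar\psi\\ \psi&0\end{pmatrix},\qquad V_2=-\frac{i\la}2\sigma_3+Y,\\
V_3=i\Big(\frac{\la^2+U}2+|\psi|^2\Big)\sigma_3-\la Y-i\e\sigma_3Y_x .
\end{gather*}
Equation \eqref{gp} is equivalent to
\begin{equation}\label{curv}
\e\p_tV_2-\e\p_xV_3+[V_2,V_3]=-\tfrac i2\,\e U'\sigma_3 .
\end{equation}

Let $\eta>0$. For a solution of $\e f_x=V_2f$ the quantity $N=f^*\sigma_3f=|f_1|^2-|f_2|^2$ satisfies $\e N_x=\eta|f|^2$. So no Floquet multiplier has modulus one. Let $f$ and $g$ be the Floquet solutions which decay at $-\infty$ and at $+\infty$ respectively. Then
\begin{equation}\label{N}
N=|f_1|^2-|f_2|^2=\frac\eta\e\int_{-\infty}^x|f|^2,\qquad
|g_2|^2-|g_1|^2=\frac\eta\e\int_x^{\infty}|g|^2 .
\end{equation}
The functions $\X=f_2/f_1$ and $\Y=g_1/g_2$ are periodic in $x$, holomorphic in $\la$, and less than one in modulus. The two branches of the Weyl function of \cite{Va} are $\X$ and $1/\Y$.

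Put $a=(1-|\X|^2)^{-1}$ and $Z=a\X$, so that $|Z|^2=a^2-a$. We have
\begin{equation}\label{ric}
\e\X_x=i\la\X+\psi-\bar\psi\X^2,\qquad \e a_x=2\Re(\bar\psi Z)-2\eta|Z|^2 .
\end{equation}
The densities \eqref{dens} are $\ga^\e=\eta(a-\frac12)$ and $\om^\e=-2\xi\ga^\e+2\eta\Im(\bar\psi Z)$. Hence
\begin{equation}\label{gZ}
(\ga^\e)^2=\frac{\eta^2}4+\eta^2|Z|^2,\qquad 0\le\ga^\e-\frac\eta2\le\eta\min(|Z|,|Z|^2).
\end{equation}

\begin{lem}\label{bound}
Let $m=2$ or $4$ and $0\le\chi\in C_0^\infty(\R)$. At each time
$$
\|\chi\,\eta Z\|_m\le\|\chi\psi\|_m+2\e\|\chi'\|_m .
$$
For the norms over a period, $\|\eta Z\|_m\le\|\psi\|_m$.
\end{lem}

\begin{proof}
We have $|Z|^{m-2}a_x=\p_xP(a)$, where $P(a)=\int_1^a(b^2-b)^{m/2-1}db\le|Z|^{m-1}$. Multiply the second equation in \eqref{ric} by $\chi^m|Z|^{m-2}$, integrate by parts, and apply H\"older's inequality. Over a period take $\chi=1$.
\end{proof}

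These bounds do not deteriorate as $\eta\to0$.

\subsection{Evolution of the Weyl function.}
Let $w_j=(V_j)_{11}+(V_j)_{12}\X$ for $j=2,3$. These functions are holomorphic in $\la\in\C_+$.

\begin{lem}\label{bal}
We have $|\p_\la\X|\le(2\eta a)^{-1}$ and
\begin{equation}\label{harm}
\ga^\e=\Re w_2-\frac\e2\p_x\log a,\qquad
\Big|\om^\e-\Re w_3+\frac\e2\p_t\log a\Big|\le\frac{\e\delta}{2\eta}.
\end{equation}
The function $r=\p_t\ga^\e-\p_x\om^\e$ satisfies
\begin{equation}\label{src}
|r|\le\delta|Z|,\qquad |r-U'\p_\xi\ga^\e|\le\e\|U''\|_\infty|Z|/\eta .
\end{equation}
\end{lem}

\begin{proof}
Normalize $f_1(0,t,\la)=1$. Put $h=\e f_t-V_3f$ and define $c$ and $R$ by $h=cf+\e f_1R\,(0,1)^T$. The function
$$
\e R=\e\X_t-(V_3)_{21}-(V_3)_{22}\X+w_3\X
$$
is periodic. By \eqref{curv}, $\e h_x=V_2h-\frac i2\e U'\sigma_3f$. So $\det(f,h)=\e f_1^2R$ has $x$-derivative $iU'f_1f_2$, and it vanishes at $-\infty$. The same argument applies to $\p_\la f$. We obtain
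\begin{equation}\label{R}
R=\frac i{\e f_1^2}\int_{-\infty}^xU'f_1f_2\,dy,\qquad
\p_\la\X=\frac i{\e f_1^2}\int_{-\infty}^xf_1f_2\,dy .
\end{equation}
By \eqref{N}, $|R|\le\delta/(2\eta a)$ and $|\p_\la\X|\le1/(2\eta a)$. Since $\e N_x\ge\eta N$, we also have
$$
|R-U'\p_\la\X|\le\frac{\|U''\|_\infty}{2\e|f_1|^2}\int_{-\infty}^x(x-y)|f|^2dy
=\frac{\|U''\|_\infty}{2\eta|f_1|^2}\int_{-\infty}^xN\,dy\le\frac{\e\|U''\|_\infty}{2\eta^2a}.
$$

The Hermitian parts of $\sigma_3V_2$ and $\sigma_3V_3$ are $\eta/2$ and $-\xi\eta-i\eta\sigma_3Y$. Therefore
$$
\frac\e2\p_x\log N=\ga^\e,\qquad \frac\e2\p_t\log N=\om^\e+\frac{\Re f^*\sigma_3h}N .
$$
The last fraction equals $\Re c-\e a\Re(\bar\X R)$. Also $N=|f_1|^2/a$, $\e\p_x\log f_1=w_2$ and $\e\p_t\log f_1=w_3+c$. This gives \eqref{harm}.

Finally, $\e\p_x\Re f^*\sigma_3h=\eta\Re f^*h$, and so
$$
r=\p_x\frac{\Re f^*\sigma_3h}N=\frac{\eta}{\e N^2}\Re\big(Nf^*h-|f|^2f^*\sigma_3h\big)=2\eta a^2\Re(\bar\X R).
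$$
Since $\p_\xi\ga^\e=2\eta a^2\Re(\bar\X\p_\la\X)$, the bounds on $R$ give \eqref{src}.
\end{proof}

Let $p=(x,t)$ and $q=(y,s)$. We join $q$ to $p$ by the vertical segment from $q$ to $(y,t)$, followed by the horizontal segment. Let $T(p,q,\la)$ be the solution of $\e\,dT=(V_2\,dx+V_3\,dt)T$ along this path, equal to $I$ at $q$. It is entire in $\la$ and $\det T=1$. With $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have $\sigma_1\overline{V_j(\la)}\sigma_1=V_j(\bar\la)$, so $\|T(\bar\la)\|=\|T(\la)\|$. Along the same path put
$$
J=\int\ga^\e dx+\om^\e dt,\qquad \Lambda=\int\ga^\e|dx|+|\om^\e||dt| .
$$

\begin{lem}\label{trans}
Let $b=\frac\e2\log(100\,a(p)a(q))$ and $\theta=C\e\delta|t-s|/\eta$, where $C$ is a suitable absolute constant. Then for $\eta>0$
$$
0\le\e\log\|T\|\le\Lambda+b+\theta,\qquad
\big|\e\log\|T\|-|J|\big|\le b+\theta e^{2\Lambda/\e}.
$$
\end{lem}

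\begin{proof}
Let $E$ be the matrix with columns
$$
e_-=\sqrt a\,(1,\X)^T,\qquad e_+=\frac{(\Y,1)^T}{\sqrt a\,(1-\X\Y)} .
$$
Then $\det E=1$. Since $|1-\X\Y|\ge1/(2a)$, we have $\|E^{\pm1}\|^2\le10a$. Write $T=E(p)BE(q)^{-1}$. Then $\e\log\|T\|$ and $\e\log\|B\|$ differ by at most $b$. Moreover $\e\,dB=(A_2dx+A_3dt)B$, with the traceless matrices
$$
A_2=E^{-1}(V_2E-\e E_x),\qquad A_3=E^{-1}(V_3E-\e E_t).
$$
The matrix $A_2$ is diagonal, and by \eqref{harm} its real part is $\ga^\e\sigma_3$. Next,
$$
V_3e_--\e\p_te_-=\Big(w_3-\frac\e2\p_t\log a\Big)e_--\e\sqrt a\,R\,(0,1)^T .
$$
The last term contributes $O(\e\delta/\eta)$ to the first column of $A_3$. As in \eqref{R}, $\det(g,\e g_t-V_3g)=-i\int_x^\infty U'g_1g_2$. So by \eqref{N}
$$
|(A_3)_{12}|=|\det(V_3e_+-\e\p_te_+,e_+)|
\le\frac{\e\delta}{2\eta}\,\frac{(1-|\X|^2)(1-|\Y|^2)}{|1-\X\Y|^2}\le\frac{\e\delta}{2\eta}.
$$
Thus, by \eqref{harm}, $A_3$ is a diagonal matrix with real part $\om^\e\sigma_3$ plus an error $O(\e\delta/\eta)$.

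Gronwall's inequality gives $\e\log\|B\|\le\Lambda+\theta$. Now write $B=B_0B_1$, where $B_0$ solves the equation without the error. Then $\e\log\|B_0\|=|J|$. In the equation for $B_1$ the error is conjugated by $B_0$, so $\e\log\|B_1^{\pm1}\|\le\theta e^{2\Lambda/\e}$.
\end{proof}

\subsection{Recovery of the density at infinity.}
Here the period is one. A family of functions $\psi\in L^2(\T)$, each with its own $\e$, is \emph{tame} if for every $\tau>0$ there is $C_\tau$ such that each member can be written as
$$
\psi=\psi_1+\psi_2,\qquad \|\psi_1\|_\infty+\|\e\p_x\psi_1\|_2\le C_\tau,\qquad\|\psi_2\|_2\le\tau .
$$
For a tame family $|\psi|^2$ is uniformly integrable. A family of \emph{bounded energy}, that is, with
$$
\sup\int_\T\e^2|\psi_x|^2+|\psi|^4\,dx<\infty,
$$
is tame: take $\psi_1=\psi\min(1,K/|\psi|)$ with $K$ large.

\begin{lem}\label{tame}
On a tame family, uniformly,
\begin{equation}\label{mass}
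\big\||\psi|^2-\kappa\big(\ga^\e(\cdot,i\kappa)-\kappa/2\big)\big\|_{1}\to0,\qquad\kappa\to\infty .
\end{equation}
If $U=0$ and the initial data are tame, then the values of the solutions at all times form a tame family.
\end{lem}

\begin{proof}
Take $\la=i\kappa$. Then $\kappa(\ga^\e-\kappa/2)=\kappa^2(a-1)=\kappa^2\bar\X Z$. Let
$$
\DD_\kappa=\int_\T|\psi|^2-\kappa(\ga^\e-\kappa/2)\,dx .
$$
Integrating the first identity in \eqref{harm} and the second identity in \eqref{ric}, we find
$$
\DD_\kappa=\Re\int_\T\bar\psi(\psi-\kappa\X)\,dx=\|\psi-\kappa Z\|_2^2+\kappa^2\|a-1\|_2^2 .
$$
Since $|Z-\X|\le a-1$, both $\kappa Z$ and $\kappa\X$ lie within $\sqrt{2\DD_\kappa}$ of $\psi$ in $L^2$.

By \eqref{ric}, $\kappa\X=(1+\e\p_x/\kappa)^{-1}(\psi-\bar\psi\X^2)$. Also $\|\X\|_2\le\|\psi\|_2/\kappa$. So on a tame family
$$
\|\psi-\kappa\X\|_2\le2\tau+C_\tau(1+\|\psi\|_2)/\kappa .
$$
Hence $\DD_\kappa\to0$ uniformly, and \eqref{mass} follows.

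If $U=0$, then $\|\psi\|_2$ and $\DD_\kappa$ are conserved, the latter by \eqref{src}. At any time take $\psi_1=\kappa\X$ with $\kappa$ large. Then $\|\psi_1\|_\infty\le\kappa$ and $\|\e\p_x\psi_1\|_2\le3\kappa\|\psi\|_2$.
\end{proof}

\subsection{Weak limits.}
Consider smooth periodic solutions $\psi_j$ with parameters $\e_j\to0$, and with fields $U_j$ for which $\delta_j$ is bounded. We write $\ga_j,\om_j$ for their densities \eqref{dens}.

\begin{lem}\label{weak}
Let $|\psi_j|^2$ be uniformly integrable on a bounded open rectangle $\Omega\subset\R^2$. Along a subsequence, $|\psi_j|^2$, $\ga_j$ and $\om_j$ converge weakly in $L^1_\loc(\Omega)$, for every $\la\in\C_+$. At almost every point of $\Omega$ the limits $\varrho,\ga,\om$ satisfy $\ga,\om\in\HH$ and, for all $\la\in\C_+$,
\begin{equation}\label{ineq}
\frac\eta2\le\ga\le\sqrt{\varrho+\frac{\eta^2}4},\qquad
(\om+2\xi\ga)^2\le4\varrho\Big(\varrho+\frac{\eta^2}4-\ga^2\Big).
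\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{bound}, $\ga_j$ and $\eta\bar\psi_jZ_j$ are locally uniformly integrable. By the bound on $\p_\la\X$ they are locally Lipschitz maps from $\C_+$ to $L^1_\loc$, uniformly in $j$. A diagonal argument gives the subsequence. By \eqref{harm}, the integrals of $\ga$ and $\om$ against a test function on $\Omega$ are harmonic in $\la$. So $\ga$ and $\om$ have versions which are harmonic in $\C_+$ at almost every point.

Let $c$ be the weak limit of $\eta\bar\psi_jZ_j$. Then $\om+2\xi\ga=2\Im c$. By \eqref{ric}, $\eta^2|Z_j|^2\to\Re c$ in distributions. The Cauchy--Schwarz inequality and \eqref{gZ} give
$$
|c|^2\le\varrho\Re c,\qquad \ga^2\le\eta^2/4+\Re c .
$$
Thus $0\le\Re c\le\varrho$ and $(\Im c)^2\le\varrho(\varrho-\Re c)$. This proves \eqref{ineq} almost everywhere for a countable dense set of $\la$, and then for all $\la$ by continuity. In particular $\ga,\om\in\HH$.
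\end{proof}

\section{The closure relation.}

\subsection{The current is determined by the Lyapunov exponent.}
Let $\SH$ be the set of $h\in\HH$ such that $|h|$ is subharmonic in the whole plane.

\begin{thm}\label{closure}
Let $\ga,\om\in\HH$ and $\ga\ge|\eta|/2$. The pair is compatible if and only if $\om+v\ga\in\SH$ for every real constant $v$. For a given $\ga$ there is at most one compatible $\om$ such that $\om+\xi|\eta|$ is negligible.
\end{thm}

We first collect the properties of $\SH$. By $D_R$ we denote the disc $|\la|<R$, and $h_\pm=\max(\pm h,0)$.

\begin{lem}\label{S}
Let $h\in\SH$. Then $h\in H^1_\loc(\C)$ and $\|\nabla h\|_{L^2(D_R)}\le C\|h\|_{L^\infty(D_{2R})}$. The functions $h_\pm$ are subharmonic. If $h$ is negligible, then $h=0$.
\end{lem}

\begin{proof}
Caccioppoli's inequality gives the gradient bound for $|h|$. In $\C_+$ we have $|\nabla h|=|\nabla|h||$ almost everywhere. So $h$ is in $H^1$ on half-discs, and by even reflection on discs.

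Let $0\le\phi\in C_0^\infty(\C)$ and $\zeta=\min(h_+/\tau,1)$. Then
$$
\int\zeta\,\nabla h_+\cdot\nabla\phi\le\int\nabla|h|\cdot\nabla(\zeta\phi)\le0 .
$$
Letting $\tau\to0$ shows that $h_+$ is subharmonic. The same holds for $h_-$.

Let $h$ be negligible. The two sectors $|\eta|<|\xi|/2$ have opening less than $\pi/2$, so $|h|$ is bounded in them by the Phragm\'en--Lindel\"of principle. A bounded subharmonic function in the plane is constant. The constant is zero because $h(i\kappa)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
\emph{Step 1.} Suppose that $\om+v\ga\in\SH$ for all $v$. Dividing by $v\to\infty$ we get $\ga\in\SH$. By Lemma \ref{S}, $\ga$ and $\om$ belong to $H^1_\loc$ and are differences of locally bounded subharmonic functions. Their radial mollifications converge in $H^1_\loc$, and also pointwise everywhere with local bounds. We use the pointwise limits as values on the real axis. Then, for $h,\tilde h$ in the span of $\ga$ and $\om$, and $\phi\in C_0^\infty(\C)$,
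\begin{equation}\label{pair}
\int\phi\tilde h\,d(\Delta h)=-\int\nabla h\cdot\nabla(\phi\tilde h).
\end{equation}
Take $h=\tilde h=\om+v\ga$ and $\phi\ge0$. The right side equals $-\int\nabla|h|\cdot\nabla(\phi|h|)\ge0$. Let $\alpha$ and $\beta$ be the densities of $\Delta\om$ and $\Delta\ga$ with respect to the measure $|\Delta\om|+\Delta\ga$. Almost everywhere for this measure,
$$
(\om+v\ga)(\alpha+v\beta)\ge0\qquad\text{for all rational }v .
$$
The discriminant of this polynomial in $v$ is $(\ga\alpha-\om\beta)^2$, so $\ga\alpha=\om\beta$. By \eqref{pair} this is \eqref{clo}.

\emph{Step 2.} Let $(\ga,h)$ be a compatible pair. We show that $h\in\SH$. Put $u=h_+$. Let $\varphi\ge0$ be bounded, compactly supported and in $H^1$. Test \eqref{clo} with $\varphi\min(u/\tau,1)$. The terms in which the second factor is differentiated are
$$
\frac1\tau\int_{0<h<\tau}\varphi\,\big(\ga|\nabla h|^2-h\nabla\ga\cdot\nabla h\big).
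$$
The first is nonnegative and the second tends to zero with $\tau$. Hence
$$
\int(\ga\nabla u-u\nabla\ga)\cdot\nabla\varphi\le0 .
$$
Take $\varphi=\phi/(\ga+\tau)$ with $0\le\phi\in C_0^\infty$. Add the inequality $\int\nabla\ga\cdot\nabla\big(u\phi\ga(\ga+\tau)^{-2}\big)\le0$, which holds because $\ga$ is subharmonic. The result is
$$
\int\frac{\ga}{\ga+\tau}\nabla u\cdot\nabla\phi
\le\int\frac{\tau u}{\ga+\tau}\Big(\frac{\nabla\ga\cdot\nabla\phi}{\ga+\tau}-\frac{2\phi|\nabla\ga|^2}{(\ga+\tau)^2}\Big)
\le\int_{\phi>0}\frac{\tau u}{\ga+\tau}\,\frac{|\nabla\phi|^2}{8\phi}.
$$
The ratio $|\nabla\phi|^2/\phi$ is bounded, and $\ga>0$ almost everywhere. Letting $\tau\to0$ we see that $h_+$ is subharmonic. The same holds for $h_-$, so $h\in\SH$.

\emph{Step 3.} If $(\ga,\om)$ is compatible, so is $(\ga,\om+v\ga)$, and Step 2 gives $\om+v\ga\in\SH$. If $\om_1$ and $\om_2$ are as in the last assertion, then $\om_1-\om_2$ is negligible and belongs to $\SH$ by Step 2. It vanishes by Lemma \ref{S}.
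\end{proof}

\subsection{A comparison principle.}
We shall use the following consequence of the mean value inequality. Nonnegative subharmonic functions which tend to zero in $L^1_\loc$ tend to zero locally uniformly.

\begin{lem}\label{comp}
Let $F_y\in\HH$, $y\in\R$, depend continuously on $y$ in $L^1_\loc(\C)$. Assume that $F_y-F_{y'}\in\SH$ and $F_y-F_{y'}\ge(y-y')|\eta|/2$ for $y>y'$. If $G_1-F_y\in\SH$ and $G_2-F_y\in\SH$ for all $y$, then $G_1-G_2\in\SH$.
\end{lem}

\begin{proof}
The function $W=G_1-G_2$ belongs to $\HH\cap H^1_\loc$. Fix a disc $D$ and $\tau>0$. The subharmonic functions $(G_i-F_y)_+$ and $(F_{-y}-G_i)_+$ decrease to zero almost everywhere as $y\to+\infty$. So they tend to zero uniformly on $D$. Using also the continuity in $y$, we find $y_0<\dots<y_m$ such that on $D$
$$
F_{y_0}-\tau\le G_i\le F_{y_m}+\tau,\qquad F_{y_{j+1}}-F_{y_j}\le\tau .
$$
Put
$$
b_j=\min\{(G_1-F_{y_j})_+,\,(F_{y_j}-G_2)_+\},\qquad b=\textstyle\sum_j b_j .
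$$
Where $W\ge4\tau$, some $F_{y_j}$ lies within $\tau$ of $(G_1+G_2)/2$. So $b\ge\tau$ there.

Let $0\le\phi\in C_0^\infty(D)$ and $\zeta=\min((W-4\tau)_+/\tau,1)$. Then $\zeta\phi$ is the sum of the nonnegative $H^1$ functions $\varphi_j=\zeta\phi\,b_j/\max(b,\tau)$. On the set $\{\varphi_j\neq0\}$,
$$
W=|G_1-F_{y_j}|+|F_{y_j}-G_2| ,
$$
and the gradients of the two sides agree almost everywhere on this set. Outside it $\nabla\varphi_j=0$ almost everywhere. The right side is subharmonic, so $\int\nabla W\cdot\nabla\varphi_j\le0$. Summing over $j$,
$$
\int\zeta\,\nabla W\cdot\nabla\phi\le\int\nabla W\cdot\nabla(\zeta\phi)\le0 .
$$
Letting $\tau\to0$ shows that $W_+$ is subharmonic. By symmetry so is $W_-$.
\end{proof}

\section{The hydrodynamic limit.}

\subsection{Derivation of the kinetic equation.}
From now on $\e$ runs through a sequence tending to zero, and $\psi^\e$ solves \eqref{gp} on $\T$. We make one of two assumptions.
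\begin{itemize}
\item[(A)] $U=0$ and the initial data are tame.
\item[(B)] $U$ is any smooth field and the initial data have bounded energy.
\end{itemize}
For fixed $\e$ the solution is global and depends continuously on the data, and smooth data give smooth solutions. In case (A) this holds in $L^2$, by Bourgain's theorem \cite{Bo}. In case (B) it holds in the algebra $H^1$, by conservation of mass and energy.

\begin{thm}\label{main}
Assume {\rm(A)} or {\rm(B)}. Every subsequence has a further subsequence along which, for all $\la\in\C_+$ and $t\in\R$,
\begin{gather*}
\ga^\e(\cdot,t,\la)\rightharpoonup\ga(\cdot,t,\la)\ \text{ in }L^2(\T),\qquad
|\psi^\e(\cdot,t)|^2\rightharpoonup\varrho(\cdot,t)\ \text{ in }L^1(\T),\\
\om^\e(\cdot,\cdot,\la)\rightharpoonup\om(\cdot,\cdot,\la)\ \text{ in }L^1_\loc(\R^2).
\end{gather*}
Every such limit has the following properties.
\begin{itemize}
\item[(i)] $\ga$ is weakly continuous in $t$, and $\p_t\ga=\p_x\om+U'\p_\xi\ga$ in distributions.
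\item[(ii)] For almost all $(x,t)$ the pair $(\ga,\om)$ is compatible and $\om+\xi|\eta|$ is negligible. That is, $\om=\om[\ga]$.
\item[(iii)] For every $t$, $\varrho=\lim_{\kappa\to\infty}\kappa(\ga(i\kappa)-\kappa/2)$ in $L^1(\T)$.
\end{itemize}
\end{thm}

The main step is the next lemma, which glues the two half-planes in the limit.

\begin{lem}\label{glue}
In the situation of Lemma \ref{weak} assume that $\delta_j=0$ or, more generally, that $\e_j\log\delta_j\to-\infty$. Then on each rectangle $Q\Subset\Omega$ we have $\ga=F_x$ and $\om=F_t$, where $|F(p,\cdot)-F(q,\cdot)|$ is subharmonic for almost all $(p,q)\in Q^2$. The pair $(\ga,\om)$ is compatible almost everywhere in $\Omega$.
\end{lem}

\begin{proof}
We may assume that $Q$ contains the origin. Fix $\la\in\C_+$ and let $F_j(p)=J_j(p,0)$. Then
$$
\p_xF_j=\ga_j,\qquad \p_tF_j=\om_j+\int_0^xr_j .
$$
The last term tends to zero in $L^1(Q)$, by \eqref{src}. By Rellich's theorem, $F_j$ minus its mean converges in $L^1(Q)$ to the function $F$ of mean zero with $F_x=\ga$ and $F_t=\om$. It follows that $J_j(p,q)\to F(p)-F(q)$ in $L^1(Q^2)$.

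Put $u_j(p,q,\la)=\e_j\log\|T_j(p,q,\la)\|$. This function is nonnegative, even in $\eta$, and subharmonic in $\la\in\C$. By Lemma \ref{bound}, $\Lambda_j$ is bounded in $L^1(Q^2)$ and $\eta a_j$ is bounded in $L^1(Q)$, uniformly for $\la$ in a bounded subset of $\C_+$. For fixed $\la$, the assumption on $\delta_j$ gives $b_j+\theta_je^{2\Lambda_j/\e_j}\to0$ in measure on $Q^2$. So Lemma \ref{trans} shows that, for every $R$,
$$
u_j\to|F(p)-F(q)|\ \text{ in measure on }Q^2\times D_{2R},
$$
and that $\int_{Q^2}u_j\,dp\,dq\le C_R/|\eta|$ on $D_{2R}$. Pass to a subsequence which converges almost everywhere.

Since $|\eta|^{-1/2}$ is locally integrable, $u_j^{1/2}$ is bounded in $L^1(Q^2\times D_{2R})$. By Fatou's lemma, $\liminf_j\int_{D_{2R}}u_j^{1/2}<\infty$ for almost all $(p,q)$. A nonnegative subharmonic function satisfies
$$
\sup_{D_R}u\le C_R\Big(\int_{D_{2R}}u^{1/2}\Big)^2,
$$
see \cite[Theorem 4.1]{HL}. So for almost every $(p,q)$ some subsequence of $u_j$ is bounded on $D_R$. By dominated convergence its limit $|F(p)-F(q)|$ is subharmonic there.

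The functions $F,\ga,\om$ belong to $L^1(Q\times D_R)$. Translation is continuous in $L^1$. Hence, for every $v$ and $\tau$, the function $|F(x+v\tau,t+\tau)-F(x,t)|$ is subharmonic for almost all $(x,t)$ at which it is defined. Divide by $\tau$ and let $\tau\downarrow0$. We get $\om+v\ga\in\SH$ almost everywhere for all rational $v$, and then for all $v$. Now apply Theorem \ref{closure}.
\end{proof}

We shall also use the div--curl lemma \cite{Mu} in the following form. Suppose that two sequences of pairs $(\alpha_j,\beta_j)$ and $(\tilde\alpha_j,\tilde\beta_j)$ converge weakly in $L^2_\loc$ on a plane domain, and that $\p_t\alpha_j-\p_x\beta_j$ and $\p_t\tilde\alpha_j-\p_x\tilde\beta_j$ are bounded in $L^2_\loc$. Then $\alpha_j\tilde\beta_j-\beta_j\tilde\alpha_j$ converges in distributions to the same expression in the limits.

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $\e$ the map $\psi\mapsto\X$ is continuous from $L^2(\T)$ to $C(\T)$, locally uniformly in $\la\in\C_+$. So we can replace the data by smooth data, keeping (A) or (B), in such a way that $\psi^\e,\ga^\e,\om^\e$ change by at most $\e$ in $L^2(\T)$ whenever $|t|,|\la|,1/\eta\le1/\e$. Thus we assume that the solutions are smooth. Their values at all times form a tame family. This follows from Lemma \ref{tame} in case (A), and from conservation of mass and energy in case (B).

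\emph{Step 1. The conservation law.} Apply Lemma \ref{weak} on an increasing sequence of rectangles. By Lemma \ref{bound}, for fixed $\la$ and uniformly in $t$, the function $\ga^\e$ is bounded in $L^2(\T)$, while $\om^\e$ and $r$ are bounded in $L^1(\T)$. So $\int\chi\ga^\e dx$ is uniformly Lipschitz in $t$ for smooth $\chi$. This gives convergence of $\ga^\e$ at every time, and weak continuity of the limit. The second bound in \eqref{src} gives the equation in (i). Formula \eqref{mass} gives convergence of $|\psi^\e(\cdot,t)|^2$, and (iii).

\emph{Step 2. Behavior at infinity.} By \eqref{ineq}, almost everywhere,
\begin{equation}\label{inf}
|\om|\le C(|\la|^2+\varrho),\qquad |\om+\xi\eta|\le2\varrho\,(1+|\xi|/\eta),
\end{equation}
and
$$
\om(i\kappa)^2\le4\varrho\,\big(\varrho-\kappa(\ga(i\kappa)-\kappa/2)\big).
$$
The function $\ga-\eta/2$ is nonnegative and harmonic in $\C_+$. By the Herglotz formula, $\kappa(\ga(i\kappa)-\kappa/2)$ is nondecreasing in $\kappa$. By (iii) it tends to $\varrho$ almost everywhere. Hence $\om+\xi|\eta|$ is negligible.

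In case (A) compatibility follows from Lemma \ref{glue}, and the proof is complete. From now on we assume (B).

\emph{Step 3. Weakly continuous functionals.} Consider functionals of the form
$$
\LL(\ga,\om)=\int K_1\ga+\int K_2\om+\iint K_3(\la,\mu)\big(\ga(\la)\om(\mu)-\om(\la)\ga(\mu)\big).
$$
The integrals are with respect to area, and the kernels are bounded and have bounded support.

Let $\psi_j$ be any sequence as in Lemma \ref{weak} which is bounded in $L^4(\Omega)$. By Lemma \ref{bound}, $\ga_j$ is bounded in $L^4_\loc(\Omega)$ and $\om_j$ in $L^2_\loc(\Omega)$, uniformly for bounded $\la$. For fixed $\la$, the function $r_j$ is bounded in $L^2_\loc(\Omega)$. Apply the div--curl lemma for fixed $\la,\mu$, and then dominated convergence in $\la,\mu$. We get
\begin{equation}\label{dc}
\LL(\ga_j,\om_j)\rightharpoonup\LL(\ga,\om)\quad\text{in }L^{4/3}_\loc(\Omega).
\end{equation}

\emph{Step 4. From small boxes to the macroscopic scale.} Passing to a subsequence, let $\varsigma$ be the weak limit of $|\psi^\e|^3$ in $L^{4/3}_\loc(\R^2)$. Let $C_0\ge0$. Suppose that
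\begin{equation}\label{hyp}
\LL(\tilde\ga,\tilde\om)\le C_0(1+\tilde\varrho^{3/2})
\end{equation}
for every compatible pair $(\tilde\ga,\tilde\om)$ and number $\tilde\varrho$ which satisfy \eqref{ineq}. We claim that then
\begin{equation}\label{concl}
\LL(\ga,\om)\le C_0(1+\varsigma)\quad\text{almost everywhere.}
\end{equation}

Let $\ell=\e\sqrt{\log(1/\e)}$, $Q=(-1,1)^2$ and $\Omega=(-2,2)^2$. For any $p$, the function $\psi^\e(p+\ell\,\cdot)$ solves \eqref{gp} with parameter $\e'=\e/\ell$ and with a field for which $\delta'=\ell\delta$. Its densities are $\ga^\e(p+\ell\,\cdot)$ and $\om^\e(p+\ell\,\cdot)$. By the choice of $\ell$, we have $\e'\to0$ and $\e'\log\delta'\to-\infty$. Put
$$
G^\e=\LL(\ga^\e,\om^\e)-C_0(1+|\psi^\e|^3),\qquad \bar G^\e(p)=\frac14\int_QG^\e(p+\ell p')\,dp' .
$$
Fix $M>0$. Call a point $p$ good if $\int_\Omega|\psi^\e(p+\ell p')|^4dp'\le M$.

Take any sequence of good points $p_\e$. Lemmas \ref{weak} and \ref{glue} apply to the rescaled solutions. Along a subsequence they have limits $\tilde\varrho,\tilde\ga,\tilde\om$ which satisfy \eqref{ineq} and are compatible almost everywhere. By convexity, $\int_Q\tilde\varrho^{3/2}\le\liminf\int_Q|\psi^\e(p_\e+\ell\,\cdot)|^3$. So \eqref{dc} and \eqref{hyp} give $\limsup\bar G^\e(p_\e)\le0$ along this subsequence. The same reasoning applies to any subsequence of $\e$. Therefore
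$$
\limsup_{\e\to0}\ \sup_{p\text{ good}}\bar G^\e(p)\le0 .
$$
In a bounded region the remaining points have measure $O(1/M)$, and $\bar G^\e$ is bounded in $L^{4/3}$. So these points contribute $O(M^{-1/4})$ to the integral of $|\bar G^\e|$. As $M$ is arbitrary, the weak limit of $\bar G^\e$ is nonpositive. Since $\ell\to0$, it equals the weak limit of $G^\e$. By \eqref{dc}, applied now to the original sequence, that limit is $\LL(\ga,\om)-C_0(1+\varsigma)$. This proves \eqref{concl}.

\emph{Step 5. Compatibility.} Let $(\tilde\ga,\tilde\om)$ be as in \eqref{hyp} and let $D$ be a disc. By \eqref{ineq}, Theorem \ref{closure} and Lemma \ref{S}, the norms of $\tilde\ga$ and $\tilde\om$ in $L^\infty(D)\cap H^1(D)$ are at most $C_D(1+\tilde\varrho)^{1/2}$ and $C_D(1+\tilde\varrho)$ respectively. We apply Step 4 to three families of functionals. Each time a countable dense set of test functions suffices.

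First take $\LL=-\int\ga\,\Delta\phi$ with $0\le\phi\in C_0^\infty(D)$, and $C_0=0$. This shows that $\ga$ is subharmonic. Hence $\ga\in\SH\subset H^1_\loc$.

Next take $\LL=\int\om\operatorname{div}\Phi$, where $\Phi\in C_0^\infty(D;\R^2)$ and $\|\Phi\|_2\le1$. Here $C_0$ depends only on $D$. This shows that $\om\in H^1_\loc$.

Finally, for $\phi\in C_0^\infty(D)$ and rational $\sigma>0$, consider
$$
I_\sigma(\ga,\om)=\int_{|\eta|>\sigma}\nabla\phi\cdot(\ga\nabla\om-\om\nabla\ga).
$$
Let $\vartheta$ be a radial mollifier of radius $\sigma/2$. For $h\in\HH$ and $|\eta|>\sigma$ we have $h=\vartheta*h$ and $\nabla h=\nabla\vartheta*h$. So on $\HH\times\HH$ the functional $I_\sigma$ coincides with a functional of Step 3. For a compatible pair the integral over the whole plane vanishes. Estimating the integral over $|\eta|\le\sigma$ by the Cauchy--Schwarz inequality, we get
$$
|I_\sigma(\tilde\ga,\tilde\om)|\le C_\phi\,\sigma^{1/2}(1+\tilde\varrho^{3/2}).
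$$
By Step 4, $|I_\sigma(\ga,\om)|\le C_\phi\,\sigma^{1/2}(1+\varsigma)$ almost everywhere. Letting $\sigma\to0$ gives \eqref{clo}.
\end{proof}

\begin{rem}
Let us return to the real axis. Let $n$ and $j$ be the boundary values of $\ga/\pi$ and $-\om/\pi$. By \eqref{ineq} and dominated convergence, (i) gives $\p_tn+\p_xj-U'\p_kn=0$. The subharmonic functions $(\pm\om-M\ga)_+$ tend to zero locally uniformly as $M\to\infty$. So $j=0$ where $n=0$, and $j=vn$ for some function $v$. This is \eqref{kin}, and (ii) is the weak form of \eqref{vel}. By (iii) and the Herglotz formula, $\varrho=\int n\,dk$ almost everywhere.
\end{rem}

\subsection{Existence of the limit in the absence of the field.}

\begin{thm}\label{conv}
Assume {\rm(A)}. Suppose that $\ga^\e(\cdot,0,\la)\rightharpoonup\ga_0(\cdot,\la)$ in $L^2(\T)$ for every $\la\in\C_+$. Then the convergence in Theorem \ref{main} holds along the whole sequence, and the limit depends only on $\ga_0$. Namely, $\ga=F_x$ and $\om=F_t$, where $F(x,t,\cdot)$ is the unique function $G\in\HH$ such that
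\begin{itemize}
\item[(a)] $\big|G-\int_0^y\ga_0(z,\cdot)\,dz\big|$ is subharmonic for every $y\in\R$;
\item[(b)] $G-x|\eta|/2+t\,\xi|\eta|$ is negligible.
\end{itemize}
\end{thm}

\begin{proof}
Take any limit given by Theorem \ref{main} and put
$$
F(x,t)=\int_0^1\Big(\int_0^y\ga_0(z)\,dz+\int_0^t\om(y,s)\,ds+\int_y^x\ga(z,t)\,dz\Big)dy .
$$
By (i), $F$ is continuous in $(x,t)$ for each $\la$, and $F_x=\ga$, $F_t=\om$. Also $F(x,0)=\int_0^x\ga_0$. By \eqref{gZ} and Lemma \ref{bound}, at every time
$$
\|\ga-\eta/2\|_{L^1(\T)}\le C\min(1,1/\eta).
$$
Together with \eqref{inf}, this shows that $F$ is bounded when $(x,t,\la)$ is bounded. So $p\mapsto F(p,\cdot)$ is continuous in $L^1_\loc(\C)$, and $F(p,\cdot)\in\HH$ for every $p$. The same bounds give (b), since $\om(i\kappa)\to0$ in $L^1_\loc(\R^2)$ by dominated convergence.

By Lemma \ref{glue} and continuity, $F(p,\cdot)-F(q,\cdot)\in\SH$ for \emph{all} $p$ and $q$. Taking $q=(y,0)$ gives (a). It also shows that the functions $F_y=F(y,0,\cdot)$ satisfy the assumptions of Lemma \ref{comp}.

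Let $G_1$ and $G_2$ both satisfy (a) and (b). Then $G_1-G_2$ belongs to $\SH$ by Lemma \ref{comp}, and it is negligible. It vanishes by Lemma \ref{S}. So $F$ is determined by $\ga_0$. All limit points coincide, and the whole sequence converges.
\end{proof}

\begin{rem}
The functions $\psi^\e(\cdot,t)$ again satisfy the assumptions of Theorem \ref{conv}. So the maps $\ga_0\mapsto\ga(\cdot,t,\cdot)$ form a group. In particular, the limit evolution remains reversible after breaking.
\end{rem}

\subsection{Initial data.}
The assumption on $\ga^\e(\cdot,0,\la)$ is easy to check because the Weyl function is almost local. Let $y<x$, and let $m_{ij}$ be the entries of the transition matrix of $\e f_x=V_2f$ from $y$ to $x$. Then
$$
\X(x)=\frac{m_{21}+m_{22}\X(y)}{m_{11}+m_{12}\X(y)} .
$$
Since $|\X(y)|<1$, the value $\X(x)$ lies in a disc of radius $(|m_{11}|^2-|m_{12}|^2)^{-1}$. This disc depends only on $\psi|_{[y,x]}$, continuously in $L^1$. We have $-\e\p_y(|m_{11}|^2-|m_{12}|^2)=\eta(|m_{11}|^2+|m_{12}|^2)$, so the radius is at most $e^{-\eta(x-y)/\e}$. These nested discs define $\X$ for any potential in $L^1_\loc(\R)$. They also show that $\X(x)$ is continuous with respect to convergence of potentials in $L^1_\loc$.

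\begin{exa}{\bf WKB data.}
Let $\psi^\e(x,0)=A(x)e^{iS(x)/\e}$ for $0<x<1$, where $A\in L^2(0,1)$ and $S\in H^1(0,1)$ is real. Approximating $A$ by functions in $C_0^\infty(0,1)$ shows that the data are tame. For almost every $x$,
$$
e^{-iS(x)/\e}\psi^\e(x+\e y,0)\to A(x)e^{iS'(x)y}\quad\text{in }L^1_\loc(dy).
$$
A constant phase does not change $|\X|$. For a plane wave $|\X|$ is constant and is found from \eqref{ric}. Hence $\ga^\e(x,0,\la)$ converges almost everywhere to
$$
\ga_0(x,\la)=\Re\sqrt{|A(x)|^2-(\la-S'(x))^2/4}.
$$
It is bounded in $L^2$, so it also converges weakly. Thus for $U=0$ the weak semiclassical limit of $|\psi^\e(\cdot,t)|^2$ exists for all $t$. There is no restriction on the number of wells, on jumps of $A$ or on vacuum, and the data are not modified. If $A,S\in H^1(\T)$, the energy is bounded and Theorem \ref{main} applies with any $U$.
\end{exa}

\begin{exa}{\bf Junctions of stationary states.}
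Divide $[0,1)$ into finitely many intervals $I_j$. Let $\psi^\e(x,0)=\Psi_j(x/\e)$ on $I_j$, where each $\Psi_j$ is a measurable stationary ergodic process with $\mathbb E|\Psi_j(0)|^2<\infty$. For instance, the $\Psi_j$ may be infinite volume Gibbs fields of the NLS, with different temperatures and chemical potentials.

Approximate $\Psi_j$ in mean square by truncating and mollifying it, and cut off near the ends of $I_j$. The ergodic theorem then shows that the data are almost surely tame.

Let $\Gamma_j(y,\la)$ be the first density in \eqref{dens} for $\Psi_j$ on the line, with $\e=1$. It is stationary and ergodic. It has a finite second moment by Lemma \ref{bound}, whose proof uses only \eqref{ric}. Inside $I_j$ the Weyl functions of $\psi^\e(\cdot,0)$ and of $\Psi_j(\cdot/\e)$ differ by a quantity which tends to zero. Both densities are almost surely bounded in $L^2(I_j)$. So $\ga^\e(x,0,\la)-\Gamma_j(x/\e,\la)\to0$ in measure, and hence in $L^1(I_j)$. By the ergodic theorem, almost surely,
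$$
\ga^\e(\cdot,0,\la)\rightharpoonup\mathbb E\,\Gamma_j(0,\la)\quad\text{on }I_j .
$$
This holds for a countable dense set of $\la$, and then for all $\la$ by equicontinuity. Thus for $U=0$ the Euler limit exists almost surely for all times. It is deterministic and solves the kinetic equation. Gibbs fields have infinite energy, so our results cover them only for $U=0$.
\end{exa}

\end{document}
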